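\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\MF}{\mathcal{MF}}
\DeclareMathOperator{\scl}{scl}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Res}{Res}
\renewcommand{\Re}{\operatorname{Re}}

\title[Stable commutator lengths via daisy substitutions]
{Computing stable commutator lengths of Dehn twists via daisy substitutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the stable commutator length of a Dehn twist in the mapping class group $\Gamma_2$ of the closed surface of genus two is $1/15$ if the curve is non-separating and $3/5$ if it is separating, and we compute it for every positive multitwist in $\Gamma_2$. Furthermore, we show that a non-separating Dehn twist in the hyperelliptic mapping class group of genus $g$ has stable commutator length $g/(2(g+1)(2g+1))$ for any $g\geq 2$. The upper bounds in genus two come from the daisy relation of type $2$ and its lifts to branched covers. The lower bounds come from two quasimorphisms, which we build from quadratic differentials on the sphere. We also obtain a sharp Szpiro inequality for hyperelliptic Lefschetz fibrations.
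\end{abstract}

\maketitle

\section{Introduction}

Relations between Dehn twists and commutators in the mapping class group $\Gamma_g$ describe Lefschetz fibrations over surfaces. In the simplest case, an expression of $t_c^k$ as a product of $b$ commutators gives a fibration over a surface of genus $b$ with one singular fiber. Mess asked how $b$ must grow with $k$ \cite[Problem 2.13]{Ki}. The growth rate is the stable commutator length $\scl(t_c)$. Endo and Kotschick \cite{EK} proved that $\scl(t_c)\geq 1/(18g-6)$ for separating curves, Korkmaz \cite{Kor} extended this to non-separating curves, and Kotschick \cite{Kot} showed that in the latter case $\scl(t_c)$ is of order $1/g$.

Exact values have been harder to find. The value on the torus is $1/12$, and Baykur, Korkmaz and Monden \cite{BKM} used the daisy relation to show that the twist about the boundary of a surface of genus at least two has the value $1/2$. To our knowledge, no value has been determined for a Dehn twist on a closed surface of genus $g\geq 2$. The best estimates concern the hyperelliptic mapping class group $H_g$, which is all of $\Gamma_g$ for $g=2$. If $c$ is non-separating and $s_h$ bounds a subsurface of genus $h$, then by Monden \cite{Mo} and Calegari, Monden and Sato \cite{CMS},
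\[
\frac{1}{4(2g+1)}\leq \scl_{H_g}(t_c)\leq \frac{g}{2(g+1)(2g+1)},\qquad
\scl_{H_g}(t_{s_h})\geq\frac{h(g-h)}{g(2g+1)}.
\]
The paper \cite{CMS} also studies the quasimorphisms that come from $\omega$-signatures.

The goal of this paper is to settle the problem in genus two, where we prove that
\[
\scl_{\Gamma_2}(t_c)=\frac1{15},\qquad \scl_{\Gamma_2}(t_{s_1})=\frac35,
\]
and compute the stable commutator length of every positive multitwist (cf.\ Theorem~\ref{genus2}). Furthermore, we show that the above upper bound for $\scl_{H_g}(t_c)$ is the exact value for every $g\geq2$, and we improve the lower bound for every $t_{s_h}$ (cf.\ Theorem~\ref{hyper}). As an application, we replace the constant $4g+2$ in the hyperelliptic Szpiro inequality of Bogomolov, Katzarkov and Pantev \cite{BKP} by the optimal constant $2g+3+1/g$ (cf.\ Corollary~\ref{szpiro}). We do not determine $\scl(t_c)$ in the full group $\Gamma_g$ for $g\geq3$ (see Remark~\ref{higher}).

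Like Akhmedov and Monden \cite{AM}, we use the daisy relation. They rearrange a hyperelliptic word until high powers of commuting twists appear, trade these powers for other twists by daisy substitutions, and measure each substitution by its effect on the signature. We measure a substitution by its cost in commutators instead. In genus two, three versions of the daisy relation of type $2$ give all the upper bounds we need. To prove that no relation is cheaper, we construct two quasimorphisms that are extremal on these relations. They record the winding of the discriminant and of the resultant attached to a quadratic differential on the sphere. Multiple zeros of differentials were used earlier to study the signature class, notably by Hamenst\"adt \cite{Ha}. Our estimate of the defect is modelled on the positivity of the Maslov index of a positive loop, and the second quasimorphism is a counterpart of the Milnor--Wood argument of \cite{BKM}.

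The paper is organized as follows. Sections 2 and 3 collect the background on mapping class groups and quadratic differentials. Section 4 contains the technical lemmas, and in Section 5 we use them to construct the two quasimorphisms (Theorem~\ref{qm}). In Section 6 we derive upper bounds from the daisy relation (Theorems~\ref{upper2} and \ref{upperg}). Section 7 contains the proofs of the main results and some remarks.

\section{Mapping Class Groups}

Throughout, $g\geq2$ and $n=2g+2$. Let $\Sigma_g$ be the closed oriented surface of genus $g$, let $\iota$ be its hyperelliptic involution, and let $H_g\subset\Gamma_g$ be the centralizer of $\iota$. We write $t_c$ for the right-handed Dehn twist about an essential simple closed curve $c$. A \emph{multitwist} is a product of powers of twists about disjoint curves, and it is \emph{positive} if no exponent is negative.

The quotient $S=\Sigma_g/\iota$ is a sphere with $n$ marked points. Let $G$ be its mapping class group. By Birman and Hilden \cite{BH}, $H_2=\Gamma_2$, and there is a surjection $\pi\colon H_g\to G$ with kernel $\langle\iota\rangle$. For $2\leq j\leq n-2$, let $T_j\in G$ be the twist about a curve with $j$ marked points on one side. It is well defined up to conjugacy. If $c$ is non-separating, $s_h$ bounds a subsurface of genus $h$, and both are $\iota$-invariant, then
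\begin{equation}\label{images}
\pi(t_c)^2=T_2,\qquad \pi(t_{s_h})=T_{2h+1}^2 .
\end{equation}
All such twists $t_c$ are conjugate in $H_g$. If $d$ and $\iota(d)$ are disjoint and not isotopic, then $\pi(t_dt_{\iota(d)})=T_j$ for an even $j$.

\subsection{Stable commutator length}

The commutator length $\cl(x)$ is the least number of commutators with product $x$, and $\scl(x)=\lim\cl(x^k)/k$. In a group with finite abelianization, such as $\Gamma_g$ or $H_g$, this is defined for every $x$ by restricting $k$ to multiples of the order of the abelianization.

A real function $\varphi$ on a group is a \emph{quasimorphism} if its \emph{defect}
\[
D(\varphi)=\sup_{x,y}|\varphi(x)+\varphi(y)-\varphi(xy)|
\]
is finite. It is \emph{homogeneous} if $\varphi(x^k)=k\varphi(x)$ for all $k\in\Z$. A homogeneous quasimorphism is invariant under conjugation, additive on commuting elements, and zero on torsion elements. In particular, on $H_g$ it factors through $\pi$. We use the following results, which can be found in \cite[Chapter 2]{Ca}.

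\begin{thm}[\cite{Ba,Ca}]\label{bavard}
Consider a group with finite abelianization.
\begin{enumerate}
\item[(a)] $\scl(x)=\sup|\varphi(x)|/(2D(\varphi))$, where $\varphi$ ranges over the nonzero homogeneous quasimorphisms.
\item[(b)] For any quasimorphism $\psi$, the function $\bar\psi(x)=\lim\psi(x^k)/k$ is a homogeneous quasimorphism, and $D(\bar\psi)\leq2D(\psi)$.
\item[(c)] If $\varphi$ is homogeneous and $x$ is a product of $b\geq1$ commutators, then $|\varphi(x)|\leq(2b-1)D(\varphi)$.
\end{enumerate}
\end{thm}

\subsection{Daisy relation and daisy substitution}

\begin{defn}[\cite{PV,EMV}]
Take a sphere with boundary curves $\delta_0,\dots,\delta_{p+1}$, where $p\geq2$. Let $x_1,\dots,x_{p+1}$ be the curves in the usual daisy position, with $x_i$ enclosing $\delta_0$ and $\delta_i$. The \emph{daisy relation of type $p$} is
\[
t_{\delta_0}^{p-1}t_{\delta_1}\cdots t_{\delta_{p+1}}=t_{x_1}\cdots t_{x_{p+1}}.
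\]
For $p=2$ it is the lantern relation. A \emph{daisy substitution} replaces the left side by the right side inside a word.
\end{defn}

The left side commutes with every factor on the right. The next lemma bounds the cost of any substitution of this shape.

\begin{lem}\label{cost}
Suppose that $A=X_1\cdots X_{p+1}$ and that $A$ commutes with $X_{p+1}$. Then every homogeneous quasimorphism $\varphi$ satisfies
\[
|\varphi(X_1)+\cdots+\varphi(X_{p+1})-\varphi(A)|\leq(p-1)D(\varphi).
\]
\end{lem}

\begin{proof}
We have $\varphi(X_1\cdots X_p)=\varphi(AX_{p+1}^{-1})=\varphi(A)-\varphi(X_{p+1})$. This differs from $\varphi(X_1)+\cdots+\varphi(X_p)$ by at most $(p-1)D(\varphi)$.
\end{proof}

\section{Quadratic differentials}

Let $\cT$ be the Teichm\"uller space of $S$, which is homeomorphic to a Euclidean space. Let $\cQ\to\cT$ be the vector bundle of quadratic differentials that have at most simple poles at the marked points and no other poles, and let $\cQ^*$ be the complement of the zero section. We denote by $\cP\subset\cQ^*$ the open set of differentials with $n$ simple poles and $n-4$ simple zeros.

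A \emph{singular point} of $q\in\cQ^*$ is a zero or a marked point. A \emph{saddle connection} $s$ is a straight segment for the flat metric $|q|$ that joins two singular points, possibly equal, and has none in its interior. Its holonomy $\hol(s)=\int_s\sqrt q$ is defined up to sign, and $s$ is \emph{vertical} if $\Re\hol(s)=0$.

\subsection{Measured foliations}

Let $\MF$ be the space of nonzero measured foliations on $S$, with one-pronged singularities allowed at the marked points, modulo isotopy and Whitehead moves \cite{FLP}. A Whitehead move collapses a leaf segment joining two distinct singular points that are not both marked, or reverses such a collapse. Two foliations $\lambda,\mu$ \emph{fill} if $i(\lambda,\nu)+i(\mu,\nu)>0$ for all $\nu\in\MF$. The vertical foliation $v(q)$ of $q$ is given by the transverse measure $|\Re\sqrt q|$.

\begin{defn}
A foliation is \emph{simple} if it has one prong at each marked point, three prongs at every other singularity, and no leaf joining singular points.
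\end{defn}

\begin{thm}\label{HM}\mbox{}
\begin{enumerate}
\item[(a)] \cite{HM,Ga} The projection to $\cT$ and the map $v$ together define a homeomorphism $\cQ^*\to\cT\times\MF$.
\item[(b)] \cite{GM} The map $q\mapsto(v(q),v(-q))$ is a homeomorphism from $\cQ^*$ onto the open set of filling pairs in $\MF\times\MF$.
\item[(c)] \cite{Ma} The simple, uniquely ergodic foliations are dense in $\MF$. Each of them fills with every foliation that is not proportional to it.
\end{enumerate}
\end{thm}

We write $q(\lambda,\mu)$ for the inverse of the map in (b), so that $q(\mu,\lambda)=-q(\lambda,\mu)$. Let $V(\lambda)$ be the set of $q$ such that $v(q)$ is a positive multiple of $\lambda$. It is contractible by (a). A simple foliation admits no Whitehead move, so $V(\lambda)\subset\cP$ whenever $\lambda$ is simple.

\subsection{Flat geometry}

We recall some standard facts (see \cite{MS,St}). A differential $q\in\cP$ has a triangulation by saddle connections, and any given saddle connection persists under small deformations of $q$. Let $\hat S$ be the double cover of $S$ branched over the $2n-4$ singular points. The periods of $\sqrt q$ on $H_1(\hat S;\Z)$ are local coordinates on $\cP$. The two lifts of a saddle connection $s$ form a cycle $\hat s$ with period $\pm2\hol(s)$.

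\begin{defn}
A differential $q\in\cP$ is \emph{generic} if no nonzero class in $H_1(\hat S;\Z)$ has a real or purely imaginary period, and any two linearly independent classes have periods that are linearly independent over $\R$.
\end{defn}

In period coordinates this excludes countably many proper real algebraic subsets, so generic differentials are dense in $\cQ$. If $q$ is generic, then $v(q)$ and $v(-q)$ are simple.

Lift $q\in\cQ^*$ to $\Sigma_g$ and then to the universal cover $\tilde\Sigma_g$, where all cone angles are at least $2\pi$. Any two points of $\tilde\Sigma_g$ are joined by a unique geodesic, and it minimizes $\int|\Re\sqrt q|$ among the paths joining them. We call this minimum the \emph{transverse distance}.

\begin{lem}\label{real}
Let $p_u$ be a path in $\cQ^*$ along which $v(p_u)$ is constant. Let $z(u)$ be a continuous function such that each $z(u)$ is zero or the holonomy of a saddle connection of $p_u$. Then $\Re z(u)$ is constant.
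\end{lem}

\begin{proof}
The set of transverse distances between points lying over singular points is countable. It is unchanged by isotopies and Whitehead moves, so it does not depend on $u$. The continuous function $|\Re z(u)|$ takes its values in this set.
\end{proof}

\subsection{Two invariant functions}

In homogeneous coordinates on the sphere, an element of $\cQ$ has the form
\[
q=\frac{P(x,y)}{F(x,y)}\,(x\,dy-y\,dx)^2,
\]
where $F$ is a binary form of degree $n$ vanishing at the marked points and $P$ is a binary form of degree $n-4$. We set
\[
\Delta_1(q)=\frac{\disc(P)^{n-1}}{\disc(F)^{n-5}},\qquad
\Delta_2(q)=\frac{\Res(P,F)^{n-1}}{\disc(F)^{n-2}}.
\]
Both expressions are invariant under $SL_2(\C)$. They are also invariant under $(P,F)\mapsto(aP,aF)$, since $\disc(P)$, $\disc(F)$ and $\Res(P,F)$ have total degrees $2(n-5)$, $2(n-1)$ and $2(n-2)$. Hence $\Delta_1$ and $\Delta_2$ are $G$-invariant holomorphic functions on $\cQ$, and $\cP=\{\Delta_1\Delta_2\neq0\}$. They are homogeneous in $q$, of degrees
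\[
N_1=2(n-1)(n-5),\qquad N_2=n(n-1).
\]

From now on, $\Delta$ is either of the two functions and $N$ is its degree. For a path $\gamma$ in $\cP$, let $W(\gamma)$ be the total change of $\frac1{2\pi}\arg\Delta$ along $\gamma$. This number is $G$-invariant and depends only on the homotopy class of $\gamma$ in $\cP$ relative to its endpoints. Moreover $W(-\gamma)=W(\gamma)$, where $-\gamma$ is the path $\gamma$ multiplied by $-1$. The path $\theta\mapsto e^{i\theta}q$, $0\leq\theta\leq\pi$, has $W=N/2$. If $\lambda$ is simple and $q,q'\in V(\lambda)$, we write $W(q,q')$ for the value of $W$ on any path from $q$ to $q'$ in $V(\lambda)$.

\section{Lemmas}

In this section we show that a certain loop in $\cP$ has non-negative winding (Lemma~\ref{positive}). This will give the bound on the defect in Section 5.

We begin with a local model. By a \emph{core} of $p\in\cQ^*$ we mean one of the following:
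\begin{itemize}
\item a saddle connection joining a zero to a different singular point, when $p\in\cP$;
\item an unmarked double zero, or a marked point at which $p$ is finite and nonzero, when all the other singular points are simple zeros and simple poles.
\end{itemize}
Let $U$ be a disk around a core that contains no other singular point. For $q$ near $p$, the disk $U$ contains either two zeros, or one zero and one marked point, and these two points may coincide. Thus $\sqrt q$ is single valued on $\partial U$, and after choosing its sign we can define
\[
z(q)=\frac12\oint_{\partial U}\sqrt q .
\]

\begin{lem}\label{local}
For $q$ near $p$, the following hold.
\begin{enumerate}
\item[(a)] If the two points in $U$ coincide, then $z(q)=0$. Otherwise they are joined by a saddle connection in $U$ with holonomy $\pm z(q)$.
\item[(b)] $\Delta$ is $z^e$ times a nowhere zero continuous function. Here $e\in\{0,n-1\}$ depends only on $\Delta$ and on whether $U$ contains a marked point.
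\end{enumerate}
\end{lem}

\begin{proof}
If the two points are joined by a saddle connection in $U$, then collapsing $\partial U$ onto it shows that its holonomy is $\pm z(q)$. This proves the lemma when $p\in\cP$, since $z$ and $\Delta$ are then nonzero.

Suppose that $p\notin\cP$. In a local coordinate $w$ we have
\[
q=f(w)\big((w-w_0)^2-a\big)\,dw^2\quad\text{or}\quad q=f(w)\,\frac{w-a}{w}\,dw^2 .
\]
Here $f$ is nowhere zero, $f$, $w_0$ and $a$ depend continuously on $q$, and $a=0$ at $p$. We put $w_0=0$ in the second case. Expanding the square root in powers of $a$ gives, in both cases,
\[
z=\pm\frac{\pi i}{2}\,a\,\big(\sqrt{f(w_0)}+O(a)\big).
\]
In the first case $\disc(P)$ is $a$ times a unit and $\Res(P,F)\neq0$. In the second case $\Res(P,F)$ is $a$ times a unit and $\disc(P)\neq0$. This proves (b).

As $q\to p$, the flat distance between the two points tends to zero, while their distance to $\partial U$ does not. So if they are distinct, a shortest path between them lies in $U$ and is a saddle connection. This proves (a).
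\end{proof}

\begin{lem}\label{isotopy}
Let $p_u$ be a path in $\cP$ along which $v(p_u)$ is constant. Then there is an isotopy of $S$ that carries the singular points and the vertical measured foliation of $p_0$ to those of $p_u$.
\end{lem}

\begin{proof}
It suffices to work near one value of $u$. Choose a triangulation by saddle connections. It persists for nearby values of $u$, and by Lemma~\ref{real} the real parts of the holonomies of its edges stay constant. Therefore the maps that are affine on each triangle preserve $|\Re\sqrt{p_u}|$.
\end{proof}

\begin{lem}\label{wall}
Let $q$ be generic. Let $p_u$, $0\leq u\leq1$, be a path in $\cQ^*$ with $p_0=e^{i\theta}q$ along which $v(p_u)$ is constant. If the path leaves $\cP$, then $p_0$ has exactly one vertical saddle connection, and it joins a zero to a different singular point.
\end{lem}

\begin{proof}
Let $u_1$ be the first value with $p_{u_1}\notin\cP$. By Lemma~\ref{isotopy}, the vertical saddle connections of $p_0$ persist for $u<u_1$. We claim that there is at least one, and that all of their lengths tend to zero as $u\to u_1$.

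As $u\to u_1$, two distinct singular points of $p_u$ converge to the same point. Choose lifts $x(u)$ and $y(u)$ of them to $\tilde\Sigma_g$ with the same limit. Their flat distance tends to zero. Their transverse distance is at most the flat distance and is constant by Lemma~\ref{isotopy}, so it is zero. Hence the geodesic from $x(0)$ to $y(0)$ is a chain of lifts of vertical saddle connections. The isotopy carries it to a vertical path without backtracking, which is the geodesic from $x(u)$ to $y(u)$. Thus some vertical saddle connection has length tending to zero.

If $s$ and $s'$ are two vertical saddle connections of $p_0$, then $\hat s$ and $\hat s'$ have parallel periods. Since $q$ is generic, these classes are linearly dependent. The same linear relation holds for all $u<u_1$, so the ratio of the lengths of $s$ and $s'$ is constant. This proves the claim.

Since $p_{u_1}\neq0$, the distances between marked points and the lengths of closed geodesics in $\Sigma_g$ stay bounded away from zero. A cycle of vertical saddle connections would lift to a closed geodesic in $\Sigma_g$. So the vertical saddle connections of $p_0$ form a forest, and none of them joins two marked points.

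Suppose that this forest has two edges $s$ and $s'$. Then $s$ has an endpoint that is not on $s'$. There are $2n-4\geq8$ singular points, so one of them lies on neither edge. Join these two points by an arc that otherwise avoids $s\cup s'$ and all singular points. Its preimage in $\hat S$ has intersection number $\pm1$ with $\hat s$ and $0$ with $\hat s'$. The same holds with $s$ and $s'$ exchanged. Hence $\hat s$ and $\hat s'$ are linearly independent, which is a contradiction.
\end{proof}

\begin{lem}\label{positive}
Let $q$ be generic, and put $\lambda_\theta=v(e^{i\theta}q)$ for $0\leq\theta\leq\pi$. Let $\nu$ be a simple foliation that fills with every $\lambda_\theta$. Let $\ell$ be the loop that
\begin{itemize}
\item follows $e^{i\theta}q$ from $\theta=0$ to $\theta=\pi$,
\item runs in $V(\lambda_\pi)$ to $q(\lambda_\pi,\nu)$,
\item follows $q(\lambda_\theta,\nu)$ from $\theta=\pi$ back to $\theta=0$, and
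\item returns to $q$ in $V(\lambda_0)$.
\end{itemize}
Then $\ell$ lies in $\cP$ and $W(\ell)\geq0$.
\end{lem}

\begin{proof}
The loop lies in $\cP$ because $\lambda_0$, $\lambda_\pi$ and $\nu$ are simple. By Theorem~\ref{HM} and the contractibility of $\cT$, there is a continuous map $E\colon[0,\pi]\times[0,1]\to\cQ^*$ with
\[
v(E(\theta,u))=\lambda_\theta,\qquad E(\theta,0)=e^{i\theta}q,\qquad E(\theta,1)=q(\lambda_\theta,\nu).
\]
Call $\theta$ \emph{regular} if $\lambda_\theta$ is simple. All but countably many $\theta$ are regular. For regular $\theta_-<\theta_+$, the map $E$ sends the counterclockwise boundary of $[\theta_-,\theta_+]\times[0,1]$ to a loop in $\cP$. Let $W[\theta_-,\theta_+]$ be the value of $W$ on this loop. It is additive under subdivision, and $W[0,\pi]=W(\ell)$.

Suppose that $W(\ell)<0$. By repeated subdivision we obtain nested intervals $[\theta_-,\theta_+]$ with regular endpoints and $W[\theta_-,\theta_+]<0$, shrinking to a point $\theta_0$. Put $p_u=E(\theta_0,u)$. If the path $p_u$ stayed in $\cP$, then $E$ would map a thin rectangle around $\{\theta_0\}\times[0,1]$ into $\cP$, and $W[\theta_-,\theta_+]$ would vanish for short intervals. So the path leaves $\cP$. In particular $\theta_0$ is not regular, and $\theta_-<\theta_0<\theta_+$.

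By Lemma~\ref{wall}, $p_0$ has exactly one vertical saddle connection, and it is a core. The only Whitehead moves available are to collapse it and to expand the resulting point in one of two ways. Hence, for each $u$, either $p_u\in\cP$ has exactly one vertical saddle connection, or $p_u$ has none and is obtained by the collapse. In both cases we obtain a distinguished core $K_u$ of $p_u$. Either all of these cores contain a marked point or none does.

Choose a disk $U$ around $K_u$ and define $z$ near $p_u$ as above. For $u'$ near $u$, Lemmas~\ref{local}(a) and \ref{real} give $\Re z(p_{u'})=0$. So the two points in $U$ coincide or are joined by a vertical saddle connection in $U$, and therefore $K_{u'}\subset U$. It follows that the functions $z$ defined by different disks agree near $p_{u'}$, up to the choice of the sign of $\sqrt q$ around $K_{u'}$. These signs can be chosen coherently along the interval. We obtain a continuous function $z(\theta,u)$ on a thin rectangle around $\{\theta_0\}\times[0,1]$. By Lemma~\ref{local}(b), for short intervals $W[\theta_-,\theta_+]$ is $e$ times the winding number of $z$ along the boundary of $[\theta_-,\theta_+]\times[0,1]$, where $e\geq0$.

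Normalize the sign so that $z(\theta_0,0)=iL$ with $L>0$. Then $z(\theta,0)=iLe^{i(\theta-\theta_0)/2}$. By Lemma~\ref{real}, $\Re z(\theta,u)$ does not depend on $u$, so
\[
\Re z(\theta,u)=-L\sin\frac{\theta-\theta_0}{2}.
\]
Thus $z$ crosses the imaginary axis exactly twice along the boundary. On the bottom side it crosses at $iL$, from right to left. On the top side it crosses from left to right, at a point $z(\theta_0,1)\neq0$. The winding number is $0$ if this point lies above the origin and $1$ if it lies below. In both cases $W[\theta_-,\theta_+]\geq0$, which is a contradiction.
\end{proof}

\section{Two quasimorphisms}

Let $\lambda_1,\lambda_2,\lambda_3$ be simple foliations that fill in pairs. Put $q_{ij}=q(\lambda_i,\lambda_j)\in V(\lambda_i)$, and define
\[
C(\lambda_1,\lambda_2,\lambda_3)=W(q_{21},q_{23})+W(q_{32},q_{31})+W(q_{13},q_{12}).
\]
This number changes sign when two of the foliations are exchanged.

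\begin{lem}\label{cocycle}
$|C(\lambda_1,\lambda_2,\lambda_3)|\leq N/2$.
\end{lem}

\begin{proof}
By Theorem~\ref{HM}, the three paths in the definition of $C$ can be chosen to depend continuously on the triple: we lift straight segments in $\cT$, keeping the vertical foliation fixed. So $C$ is continuous, and it suffices to treat a dense set of triples.

We may therefore assume that $q_{23}$ is generic. The positive multiples of the foliations $v(e^{i\theta}q_{23})$ form a nowhere dense subset of $\MF$, because they come from a complex line in one fiber of $\cQ$. By Theorem~\ref{HM}(c), we may also assume that $\lambda_1$ fills with all of them.

Apply Lemma~\ref{positive} with $q=q_{23}$ and $\nu=\lambda_1$. The third part of $\ell$ runs from $q_{31}$ to $q_{21}$, and its product with $-1$ is a path in $V(\lambda_1)$ from $q_{13}$ to $q_{12}$. Hence
\[
0\leq W(\ell)=\frac N2+W(q_{32},q_{31})+W(q_{13},q_{12})+W(q_{21},q_{23})=\frac N2+C .
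\]
Thus $C\geq-N/2$. Exchanging two of the foliations gives $C\leq N/2$.
\end{proof}

\begin{thm}\label{qm}
There are homogeneous quasimorphisms $\Phi_1$ and $\Phi_2$ on $G$, of defect at most $1$, such that for $2\leq j\leq n-2$,
\[
\Phi_1(T_j)=\frac{2j(n-j)-3(n-1)}{(n-1)(n-5)},\qquad
\Phi_2(T_j)=\frac{j(n-j)}{n(n-1)}.
\]
\end{thm}

\begin{proof}
We first construct a quasimorphism from $\Delta$. Call $q,q'\in\cP$ \emph{compatible} if $\lambda=v(q)$ and $\mu=v(q')$ are simple, and either fill or are proportional. For such a pair put
\[
\omega(q,q')=
\begin{cases}
W\big(q,q(\lambda,\mu)\big)+W\big(q(\mu,\lambda),q'\big)&\text{if $\lambda$ and $\mu$ fill,}\\
W(q,q')&\text{if they are proportional.}
\end{cases}
\]
Rescaling $\lambda$ and $\mu$ moves $q(\lambda,\mu)$ along a path $\gamma$ and $q(\mu,\lambda)$ along $-\gamma$, so it does not change the first expression. The function $\omega$ is $G$-invariant and antisymmetric. For pairwise compatible $q,q',q''$, the sum below is $0$ if two of the vertical foliations are proportional, and it is $C(v(q),v(q'),v(q''))$ otherwise. By Lemma~\ref{cocycle},
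\begin{equation}\label{triangle}
|\omega(q,q')+\omega(q',q'')+\omega(q'',q)|\leq N/2 .
\end{equation}

Fix $q_0$ such that $v(q_0)$ is simple and uniquely ergodic. By Theorem~\ref{HM}(c), every $G$-translate of $q_0$ is compatible with every differential whose vertical foliation is simple. Define $\psi(f)=\omega(q_0,fq_0)$ for $f\in G$. Applying \eqref{triangle} to $q_0$, $fq_0$ and $ff'q_0$ gives $D(\psi)\leq N/2$. By Theorem~\ref{bavard}(b), $D(\bar\psi)\leq N$.

If $p$ and $fp$ are compatible, we can apply \eqref{triangle} to the triples $(q_0,fq_0,fp)$ and $(q_0,fp,p)$. Since $\omega(fq_0,fp)=\omega(q_0,p)$, we get
\begin{equation}\label{basepoint}
|\psi(f)-\omega(p,fp)|\leq N .
\end{equation}

Next, we compute $\bar\psi(T_j)$. Take a horizontal flat cylinder of circumference $1$ and height $1$, and two planar trees of total length $1/2$ each. The trees have $j$ and $n-j$ leaves, and all their other vertices are trivalent. Glue each boundary circle of the cylinder isometrically around one of the trees. We obtain a differential $p\in\cP$ whose poles are the leaves and whose zeros are the trivalent vertices. One side of the core curve of the cylinder contains $j$ poles and $j-2$ zeros.

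Let $h_s$ be the shear $(x,y)\mapsto(x+sy,y)$. The differential $h_sp$ is obtained from $p$ by regluing the cylinder with a twist of length $s$. Therefore $h_{s+1}p=T_j^{\varepsilon}h_sp$, where the sign $\varepsilon=\pm1$ depends only on conventions and not on $j$. Replacing $p$ by some $h_sp$, we may assume that $v(p)$ is simple. Let $\gamma$ be the path $h_sp$, $0\leq s\leq1$. We claim that
\begin{equation}\label{shear}
\bar\psi(T_j^{\varepsilon})=W(\gamma).
\end{equation}

To see this, consider the orbit of $p$ under $GL_2^+(\R)/\{\pm1\}$, which lies in $\cP$. Send a point $Ap$ of the orbit to the direction on $p$ that $A$ makes vertical. This is a fibration over $\R P^1$ with contractible fibers, and the loop $e^{i\theta}p$, $0\leq\theta\leq2\pi$, covers $\R P^1$ once. Hence a loop in the orbit whose image in $\R P^1$ has degree $m$ satisfies $|W|=N|m|$.

For $k\geq1$, the foliations $\lambda=v(p)$ and $\mu=v(h_kp)$ are simple, and they are given by two distinct directions on $p$. So they fill, and $q(\lambda,\mu)$ lies in the orbit. There are two paths in the orbit from $p$ to $h_kp$. The first is $h_sp$, $0\leq s\leq k$, and has $W=kW(\gamma)$. The second runs in $V(\lambda)$ to $q(\lambda,\mu)$, multiplies it by $e^{i\theta}$ for $0\leq\theta\leq\pi$, and runs in $V(\mu)$ to $h_kp$. It has $W=\omega(p,h_kp)+N/2$. Each path makes less than one full turn in $\R P^1$, so these two values differ by at most $N$. By \eqref{basepoint}, the difference $\psi(T_j^{\varepsilon k})-kW(\gamma)$ is bounded. This proves \eqref{shear}.

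It remains to compute $W(\gamma)$. Put one of the poles of the second tree at infinity. There is an affine coordinate $w$, unique up to translation, in which
\[
h_sp=\frac{\prod_{k=1}^{n-4}(w-b_k)}{\prod_{i=1}^{n-1}(w-a_i)}\,dw^2 .
\]
Up to sign, we then have
\[
\disc(F)=\prod_{i<i'}(a_i-a_{i'})^2,\quad
\disc(P)=\prod_{k<k'}(b_k-b_{k'})^2,\quad
\Res(P,F)=\prod_{i,k}(a_i-b_k).
\]
Regluing the cylinder does not change the flat structure near the pole at infinity, which determines the normalization of $w$. So along $\gamma$ the points $a_i,b_k$ trace the pure braid given by the Dehn twist about the core curve. This braid is a full twist on the $j$ poles and $j-2$ zeros of the first tree. The difference of two of these points winds once, and all other differences have winding number zero. Up to a sign independent of $j$, the winding numbers of $\disc(F)$, $\disc(P)$ and $\Res(P,F)$ are thus $j(j-1)$, $(j-2)(j-3)$ and $j(j-2)$. Up to the same sign, $W(\gamma)$ equals
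\begin{align*}
(n-1)(j-2)(j-3)-(n-5)j(j-1)&=-2\big(2j(n-j)-3(n-1)\big)&&\text{for }\Delta_1,\\
(n-1)j(j-2)-(n-2)j(j-1)&=-j(n-j)&&\text{for }\Delta_2.
\end{align*}
We take $\Phi_i=\pm\bar\psi/N_i$, with the appropriate sign.
\end{proof}

We regard $\Phi_1$ and $\Phi_2$ as quasimorphisms on $H_g$ by composing them with $\pi$. By \eqref{images},
\begin{equation}\label{valuesg}
\Phi_2(t_c)=\frac{g}{(g+1)(2g+1)},\qquad
\Phi_1(t_{s_h})=\frac{2\big(8h(g-h)-(2g+1)\big)}{(2g+1)(2g-3)}.
\end{equation}
For $g=2$ we write $s=s_1$, and the four values are
\begin{equation}\label{values2}
\Phi_1(t_c)=\frac1{10},\qquad\Phi_1(t_s)=\frac65,\qquad
\Phi_2(t_c)=\frac2{15},\qquad\Phi_2(t_s)=\frac35.
\end{equation}

\section{Upper bounds via the daisy relation}

\begin{thm}\label{upper2}
Let $\varphi$ be a homogeneous quasimorphism on $\Gamma_2$, and put $\alpha=\varphi(t_c)$ and $\beta=\varphi(t_s)$. Then
\[
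\mathrm{(i)}\ \ |\beta-2\alpha|\leq D(\varphi),\qquad
\mathrm{(ii)}\ \ |12\alpha-\beta|\leq D(\varphi),\qquad
\mathrm{(iii)}\ \ |6\alpha+\beta/3|\leq D(\varphi).
\]
\end{thm}

\begin{proof}
Let us first prove (i). Cutting $\Sigma_2$ along two disjoint non-separating curves $c$ and $c'$ that are not isotopic gives a sphere with four holes. The daisy relation of type $2$ on it reads
\[
t_c^2t_{c'}^2=t_{x_1}t_{x_2}t_{x_3}.
\]
One of the curves $x_i$ encloses the two copies of $c$ and is separating in $\Sigma_2$. The other two are non-separating. Lemma~\ref{cost} gives $|(2\alpha+\beta)-4\alpha|\leq D(\varphi)$.

For (ii), we regard $\varphi$ as a function on $G$. By \eqref{images}, $\varphi(T_2)=2\alpha$ and $\varphi(T_3^2)=\beta$. The curve of $T_3$ cuts $S$ into two disks with three marked points each. In each disk, the daisy relation of type $2$ expresses $T_3$ as a product of three conjugates of $T_2$. Twists in different disks commute, so we can perform the two substitutions simultaneously. We obtain
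\[
T_3^2=X_1X_2X_3,
\]
where each $X_i$ is a product of two commuting conjugates of $T_2$ and commutes with $T_3$. Lemma~\ref{cost} gives (ii).

Next we prove (iii). Let $\Sigma_2\to S^2$ be the cyclic triple cover branched over four points, with local monodromies $1,1,-1,-1\in\Z/3$. On the sphere with these four marked points, the daisy relation of type $2$ becomes $t_{x_1}t_{x_2}t_{x_3}=1$. After a cyclic permutation, we may assume that $x_3$ separates the first two points from the last two. Every homeomorphism fixing the four points lifts to $\Sigma_2$, and its lifts commute with the deck transformations.

For $i=1,2$, the cover is trivial over $x_i$ and connected over each of its sides. So the preimage of $x_i$ consists of three non-separating curves, and the product $X_i$ of the twists about them is a lift of $t_{x_i}$. The preimage of $x_3$ is one separating curve $s$, and $t_s$ is a lift of $t_{x_3}^3$. Since $X_1X_2$ is a lift of $t_{x_3}^{-1}$, the element $(X_1X_2)^3t_s$ is a deck transformation. It has finite order and commutes with $t_s$, so $\varphi(X_1X_2)=-\beta/3$. As $\varphi(X_1)=\varphi(X_2)=3\alpha$, this gives (iii).
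\end{proof}

The next estimate is due to Calegari, Monden and Sato. We include a proof, since we need the relation behind it in Corollary~\ref{szpiro}.

\begin{thm}[\cite{CMS}]\label{upperg}
Every homogeneous quasimorphism $\varphi$ on $H_g$ satisfies
\[
(g+1)(2g+1)\,|\varphi(t_c)|\leq g\,D(\varphi).
\]
\end{thm}

\begin{proof}
Let $c_1,\dots,c_{2g+1}$ be the standard chain of $\iota$-invariant curves. Put
\[
X=t_{c_1}t_{c_3}\cdots t_{c_{2g+1}},\qquad Y=t_{c_2}t_{c_4}\cdots t_{c_{2g}},\qquad \Omega=(XY)^{g+1}.
\]
The element $\Omega$ is the image of the Garside half twist of the braid group on $2g+2$ strands \cite{BS}. Hence it conjugates $t_{c_i}$ to $t_{c_{2g+2-i}}$, so it commutes with $X$. Moreover $\Omega^2=(t_{c_1}\cdots t_{c_{2g+1}})^{2g+2}=1$. Collecting the powers of $X$ on the right, we obtain
\begin{equation}\label{collect}
\Omega=Y_1Y_2\cdots Y_{g+1}\,X^{g+1},\qquad Y_i=X^iYX^{-i}.
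\end{equation}
We have $\varphi(\Omega)=0$, $\varphi(Y_i)=g\varphi(t_c)$ and $\varphi(X^{g+1})=(g+1)^2\varphi(t_c)$. Now apply Lemma~\ref{cost} with $p=g+1$.
\end{proof}

\section{Computing stable commutator lengths}

\begin{thm}\label{genus2}
Let $M\in\Gamma_2$ be a positive multitwist. Let $a$ and $b$ be the sums of its exponents on non-separating and on separating curves, respectively. Then
\[
\scl(M)=\max\Big\{\frac{2a+9b}{30},\ \frac{a+12b}{20}\Big\}.
\]
In particular, $\scl(t_c)=1/15$ and $\scl(t_s)=3/5$.
\end{thm}

\begin{proof}
For a homogeneous quasimorphism $\varphi$ we have $\varphi(M)=a\alpha+b\beta$, in the notation of Theorem~\ref{upper2}. By \eqref{values2},
\[
\Phi_2(M)=\frac{2a+9b}{15},\qquad\Phi_1(M)=\frac{a+12b}{10}.
\]
Both quasimorphisms have defect at most $1$, so Theorem~\ref{bavard}(a) gives the lower bound.

If $a\geq18b$, we write
\[
a\alpha+b\beta=\frac{a-18b}{30}\,(12\alpha-\beta)+\frac{a+12b}{10}\,\Big(6\alpha+\frac\beta3\Big).
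\]
Both coefficients are non-negative, so Theorem~\ref{upper2} gives $|\varphi(M)|\leq\frac{2a+9b}{15}D(\varphi)$. If $a\leq18b$, we write
\[
a\alpha+b\beta=\frac{18b-a}{20}\,(\beta-2\alpha)+\frac{3(a+2b)}{20}\,\Big(6\alpha+\frac\beta3\Big),
\]
and obtain $|\varphi(M)|\leq\frac{a+12b}{10}D(\varphi)$. The upper bound follows from Theorem~\ref{bavard}(a).
\end{proof}

\begin{thm}\label{hyper}
Let $g\geq2$ and $1\leq h\leq g-1$. Then
\[
\scl_{H_g}(t_c)=\frac{g}{2(g+1)(2g+1)},\qquad
\scl_{H_g}(t_{s_h})\geq\frac{8h(g-h)-(2g+1)}{(2g+1)(2g-3)}.
\]
\end{thm}

\begin{proof}
The lower bounds follow from \eqref{valuesg} and Theorem~\ref{bavard}(a). The upper bound for $t_c$ follows from Theorems~\ref{upperg} and \ref{bavard}(a).
\end{proof}

The bound for $t_{s_h}$ exceeds $h(g-h)/(g(2g+1))$ exactly when $3h(g-h)>g$, which is always the case.

In the following corollary, a Lefschetz fibration may have several critical points in one fiber. We require that no vanishing cycle be null-homotopic, and we call the fibration hyperelliptic if its monodromy lies in $H_g$. Bogomolov, Katzarkov and Pantev \cite{BKP} proved the bound $m\leq(4g+2)d$ over the sphere, under hypotheses that exclude separating vanishing cycles.

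\begin{cor}\label{szpiro}
Consider a hyperelliptic Lefschetz fibration of genus $g\geq2$ over a closed surface of genus $b$, with $m>0$ critical points and $d$ singular fibers. Then
\[
m\leq\Big(2g+3+\frac1g\Big)(2b-2+d).
\]
For every $g$ there are fibrations for which equality holds.
\end{cor}

\begin{proof}
The local monodromies are positive multitwists $M_1,\dots,M_d\in H_g$, and their product is a product of $b$ commutators in $H_g$. Each $M_i$ commutes with $\iota$. So it is a product of commuting twists about $\iota$-invariant curves and of elements $t_et_{\iota(e)}$. Since $j(n-j)\geq2(n-2)$ for $2\leq j\leq n-2$, Theorem~\ref{qm} shows that each critical point contributes at least $\Phi_2(t_c)$ to $\sum\Phi_2(M_i)$. Thus
\[
\sum_{i=1}^d\Phi_2(M_i)\geq\frac{mg}{(g+1)(2g+1)}>0 .
\]
If $b\geq1$, this sum is at most $(d-1)+(2b-1)$ by Theorem~\ref{bavard}(c). If $b=0$, then $d\geq2$, and the sum is at most $d-2$ by Lemma~\ref{cost}. This proves the inequality.

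For the equality, note that \eqref{collect} defines a $\Sigma_g$-bundle over a sphere with $g+2$ holes, with boundary monodromies $Y_1,\dots,Y_{g+1}$ and $X^{g+1}\Omega^{-1}$. Pull it back to the mod $2$ homology cover of the base, which has degree $r=2^{g+1}$. Each boundary circle has $r/2$ preimages. The new boundary monodromies are conjugates of $Y^2$ and $X^{2g+2}$, so we can fill in the holes with singular fibers. The resulting fibration has $m=r(g+1)(2g+1)$ and $2b-2+d=rg$.
\end{proof}

\begin{rmk}\label{higher}
For $g\geq3$, the value in Theorem~\ref{hyper} is not the stable commutator length of $t_c$ in $\Gamma_g$. Indeed, $\Sigma_g$ is a union of $g-1$ two-holed tori glued in a cycle. Each of them is a regular neighborhood of a chain of three curves. Let $X$ be the product of the twists about the end curves of all these chains, and let $Y$ be the product of the twists about the middle curves. As in the proof of Theorem~\ref{upperg}, the element $\Omega=(XY)^2=Y_1Y_2X^2$ commutes with $X$. By the chain relation, $\Omega^2$ is the product of the squares of the twists about the $g-1$ gluing curves. All the curves involved are non-separating, so Lemma~\ref{cost} gives $5(g-1)|\varphi(t_c)|\leq D(\varphi)$ for every homogeneous quasimorphism $\varphi$ on $\Gamma_g$. Hence
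\[
\scl_{\Gamma_g}(t_c)\leq\frac1{10(g-1)}<\scl_{H_g}(t_c).
\]
In particular, no homogeneous quasimorphism on $\Gamma_g$ of defect at most $1$ restricts to $\Phi_2$. We do not know the exact value of $\scl_{\Gamma_g}(t_c)$ for $g\geq3$.
\end{rmk}

\begin{rmk}
By \eqref{values2}, the quasimorphism $\Phi_1$ attains equality in (i) and (iii) of Theorem~\ref{upper2}, and $\Phi_2$ attains equality in (ii) and (iii). So for $g=2$ both have defect exactly $1$, and each of the three daisy substitutions is as cheap as possible. It would be interesting to extend Theorem~\ref{genus2} to all multitwists with exponents of both signs, and to determine $\scl_{H_g}(t_{s_h})$ for $g\geq3$.
\end{rmk}

\end{document}
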